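\documentclass[a4paper, 11pt]{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\E{\mathbb E}
\def\M{\mathcal M}

\begin{document}

\title{\textbf{Maximal Partial Sums Associated to Convex Bodies}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that Carleson's theorem fails for summation over the dilates of a fixed convex body in every dimension $d\geq 3$. The body can be a circular double cone, or it can be smooth and strictly convex. The theorem also fails for polyhedral summation on compact Lie groups, for instance for cubic partial sums on $U(n)$, $n \geq 2$.
\end{abstract}

\section{Introduction}

By the theorem of Carleson and Hunt \cite{C,Hu}, the maximal partial sum of a Fourier series on $\T=\R/\Z$ is bounded on $L^2$, and so the series of an $L^2$ function converges almost everywhere. To pose the same question on $\T^d$ one must choose a shape over which to sum. Let $K\subset\R^d$ be a convex body, that is, a compact convex set with the origin in its interior. Writing $e(x):=e^{2\pi i x}$, we set
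\[ S_R^Kf(x):=\sum_{n\in RK\cap\Z^d}\widehat f(n)e(n\cdot x), \]
and we let $\Delta_K(N)$ be the best constant in the inequality
\begin{equation}\label{max}
\Big\|\sup_{R\leq N}|S_R^Kf|\Big\|_{L^2(\T^d)}\leq\Delta_K(N)\|f\|_{L^2(\T^d)}.
\end{equation}
The Rademacher-Menshov theorem \cite{KS} gives $\Delta_K(N)\ll_K\log(N)$. Fefferman \cite{F1} proved that $\Delta_K(N)=O(1)$ when $K$ is a polytope (see also Sj\"olin \cite{Sj} and Tevzadze \cite{T}). The case of the ball is a well-known open problem.

We consider the question of whether Carleson's theorem holds for every convex body. The ball multiplier theorem \cite{F3} gives counterexamples only below $L^2$, and in the known counterexamples in $L^2$ the summation regions are not dilates of one set. Fefferman \cite{F2} used rectangles of varying proportions. Closer to our setting, Karagulyan \cite{K2} obtained almost everywhere divergence for continuous functions along rhombi of varying shape, and along discs with moving centers. To our knowledge, no convex body with $\Delta_K(N)\neq O(1)$ was known. We prove:

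\begin{theorem}\label{coneThm}
Let $d\geq3$ and let $D:=\{\xi\in\R^d:(\xi_1^2+\dots+\xi_{d-1}^2)^{1/2}+|\xi_d|\leq1\}$. There is a continuous function $f$ on $\T^d$ such that $\limsup_{R\to\infty}|S_R^Df|=\infty$ almost everywhere. Moreover, for all large $N$,
\[ (\log(N))^{1/4}\ll\Delta_D(N).\]
\end{theorem}

Smoothness and strict convexity do not restore the theorem. They do not even improve the Rademacher-Menshov bound.

\begin{theorem}\label{smoothThm}
Let $d\geq3$. Arbitrarily close to the unit ball in the Hausdorff metric there is a symmetric convex body $K$, whose boundary is $C^\infty$ and has positive Gaussian curvature except at two points, with the following properties. There is a continuous $f$ with $\limsup_{R\to\infty}|S_R^Kf|=\infty$ almost everywhere, and $\log(N)\ll\Delta_K(N)$ for infinitely many integers $N$.
\end{theorem}

On a nonabelian group the same phenomenon occurs for polytopes. Let $G$ be a compact connected Lie group with Lie algebra $\mathfrak g$, and let $\mathfrak t$ be the Lie algebra of a maximal torus. We fix an invariant inner product and identify a weight with the vector $\lambda\in\mathfrak t$ for which the character is $\exp X\mapsto e(\langle\lambda,X\rangle)$. For a dominant weight $\lambda$, let $E_\lambda f:=d_\lambda\chi_\lambda*f$ be the projection onto the matrix coefficients of the corresponding representation. If $P\subset\mathfrak t$ is a convex polytope which is invariant under the Weyl group and has the origin in its interior, the polyhedral partial sums are
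\[ S_R^Pf:=\sum_{\lambda\in RP}E_\lambda f.\]
For semisimple $G$, Stanton and Tomas \cite{ST1,ST2} showed that these converge almost everywhere for central $f\in L^2(G)$, and that almost everywhere convergence fails in $L^p(G)$ for $p<2$. This leaves the case of general $f\in L^2(G)$.

\begin{theorem}\label{groupThm}
Suppose that some vertex of $P$ is orthogonal to a root of $G$. Then there is a continuous function $f$ on $G$ such that $\limsup_{R\to\infty}|S_R^Pf|=\infty$ almost everywhere.
\end{theorem}

This covers the cubic sums $\max_i|\lambda_i|\leq R$ on $U(n)$, $SO(2n)$, $SO(2n+1)$ and $Sp(n)$ for $n\geq2$, since $(1,\dots,1)$ is orthogonal to the root $e_1-e_2$. It covers a dense set of polytopes on every nonabelian $G$ of rank at least two (see Section \ref{sec:remarks}).

The strategy comes from the work of A. Lewko and M. Lewko \cite{LL} on multiplicative characters (see also \cite{L}). To disprove a maximal inequality in a natural ordering, they show that this ordering induces any prescribed permutation on some progression in the group, and they place a badly rearranged series on that progression. An ordering given by a convex function is unimodal on every progression, so this cannot be done directly here. We will show that the ordering given by $D$ nevertheless induces any prescribed permutation on a family of \emph{blocks}, each of which is a generalized progression attached to a node of a binary tree (Proposition \ref{pattern}). This is enough to carry the divergent rearrangement of the Haar system due to Olevskii and Ul'yanov (see \cite{KS}). The conversion of that rearrangement into trigonometric polynomials, with one new frequency at each node, follows the tree systems of Karagulyan \cite{K1,K2}. The logarithm in Theorem \ref{smoothThm} comes from an example of Demeter \cite{D}, which was applied to rearranged trigonometric series in \cite{K3}.

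\section{Connection with planar summation methods}\label{sec:planes}

Let $p_K(\xi):=\inf\{R>0:\xi\in RK\}$ be the gauge of $K$. For a trigonometric polynomial $F$ on $\T^2$ and a real function $H$ on its spectrum, we write
\[ \M_HF(x):=\max_{\tau\in\R}\Big|\sum_{H(n)\leq\tau}\widehat F(n)e(n\cdot x)\Big|.\]
Let $T:\Z^2\to\Z^d$ be linear and injective, let $n_0\in\Z^d$, and put $f(x):=e(n_0\cdot x)F(T^tx)$. The transpose $T^t:\T^d\to\T^2$ is a surjective homomorphism and so preserves measure. We have
\begin{equation}\label{restrict}
\sup_R|S_R^Kf(x)|=\M_HF(T^tx),\qquad\text{where } H(n):=p_K(n_0+Tn).
\end{equation}
Thus (\ref{max}) contains a maximal inequality for every lattice plane.

When $K=D$, the plane of points $(a,b,0,\dots,0)$ gives $H(n)=|n|$. A bound $\Delta_D(N)=O(1)$ would therefore imply both the Carleson-Hunt inequality and the convergence of circular partial sums. We use instead a plane parallel to a generator of the cone. For $a\leq A$,
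\begin{equation}\label{hdef}
p_D(a,b,0,\dots,0,A-a)=A+h(a,b),\qquad h(a,b):=\sqrt{a^2+b^2}-a.
\end{equation}
The level curves of $h$ are the parabolas $b^2=2\tau a+\tau^2$. Unlike an annulus, the region between two of these contains arbitrarily large discs, and this is the property we exploit.

\section{Auxiliary Results}

We begin with a standard category argument. Here $S_R$ denotes either $S_R^K$ on $G=\T^d$ or $S_R^P$ on $G$, and $S^*f:=\sup_R|S_Rf|$. Haar measure has total mass one.

\begin{proposition}\label{baire}
Suppose there are continuous functions $f_j$ with $|f_j|\leq1$ such that $S^*f_j\to\infty$ in measure. Then there is a continuous $f$ with $\limsup_{R\to\infty}|S_Rf|=\infty$ almost everywhere.
\end{proposition}

\begin{proof}
Let $U_m$ be the set of $f\in C(G)$ with $|\{S^*f>m\}|>1-1/m$. If $f\in U_m$, this inequality persists when $m$ is slightly increased inside the braces and $R$ is restricted to a suitable finite set. Each $S_R$ is bounded on $C(G)$, so $U_m$ is open. If $g$ has a finite Fourier series then $S^*g$ is bounded, so for any $\eta>0$ we have $g+\eta f_j\in U_m$ for large $j$. Thus $U_m$ is dense, and by Baire's theorem some $f$ lies in every $U_m$. Then $S^*f=\infty$ almost everywhere. The conclusion follows, since a bounded range of $R$ gives only finitely many partial sums.
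\end{proof}

To pass to groups we need to locate the spectrum of a rapidly oscillating function. This is a transplantation statement of the type used in \cite{KST}. For $\xi\in\mathfrak g$, let $\xi^+$ be the unique point of the closed dominant chamber conjugate to $\xi$, and put $p(\xi):=p_P(\xi^+)$. This function is continuous, positively homogeneous and $\operatorname{Ad}$-invariant, and it equals $p_P$ on $\mathfrak t$. For a smooth real function $\phi$ we define $\nabla\phi(g)\in\mathfrak g$ by $\langle\nabla\phi(g),X\rangle=X\phi(g)$, where $X$ acts as a left-invariant vector field.

\begin{proposition}\label{local}
Let $\psi\in C^\infty(G)$, let $\phi$ be smooth and real near the support of $\psi$, and put $u_t:=\psi\, e(t\phi)$. Let $r>0$. If $p(\nabla\phi)<r$ on the support of $\psi$, then $\|u_t-S^P_{tr}u_t\|_2\to0$ as $t\to\infty$. If $p(\nabla\phi)>r$ there, then $\|S^P_{tr}u_t\|_2\to0$.
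\end{proposition}

\begin{proof}
Let $\mu_t:=\sum_\lambda\|E_\lambda u_t\|_2^2\,\delta_{\lambda/t}$, and let $\mu$ be the image of $|\psi|^2dg$ under $g\mapsto(\nabla\phi(g))^+$. It suffices to show that $\mu_t\to\mu$ weakly, because the closed set $\{p\geq r\}$ in the first case, or $\{p\leq r\}$ in the second, is $\mu$-null.

Let $q$ be a homogeneous invariant polynomial of degree $m$ on $\mathfrak g$, written in the coordinates of an orthonormal basis $X_1,X_2,\dots$. Substituting $X_j/(2\pi i)$ for the coordinates and symmetrizing gives a bi-invariant differential operator $D_q$. It acts on the range of $E_\lambda$ by a scalar of the form $q(\lambda)+O((1+|\lambda|)^{m-1})$, as one sees by applying it to a highest weight vector (see \cite{Kn}, Chapter V). By the Leibniz rule,
\begin{equation}\label{leibniz}
t^{-m}D_qu_t=q(\nabla\phi)u_t+O(1/t)
\end{equation}
uniformly on $G$. For $q=|\xi|^2$ the scalar is $|\lambda|^2+2\langle\lambda,\rho\rangle\geq|\lambda|^2$, where $\rho$ is half the sum of the positive roots. Applying powers of this operator to $u_t$, we find that each moment of $\mu_t$ is bounded for $t\geq1$. Pairing (\ref{leibniz}) with $u_t$ now gives $\int q\,d\mu_t\to\int q\,d\mu$ for every invariant polynomial $q$.

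By the moment bounds the $\mu_t$ are tight, and any weak limit point $\nu$ satisfies $\int q\,d\nu=\int q\,d\mu$ for all such $q$. Taking $q=|\xi|^{2m}$ with $m\to\infty$ shows that $\nu$ has compact support. Invariant polynomials separate the orbits of a compact group, and hence the points of the closed chamber. The Stone-Weierstrass theorem gives $\nu=\mu$.
\end{proof}

Next we give a lattice version of Demeter's example. A function is called sublinear if it is convex and positively homogeneous.

\begin{proposition}\label{sector}
Let $N$ be large, let $\Omega:=\{n=(a,b)\in\Z^2:b\geq1,\ |n|\leq N\}$, and let $F(x):=\sum_{n\in\Omega}e(n\cdot x)/|n|$. There is a sublinear $H:\R^2\to\R$, positive on $\Omega$, such that $\log(N)\|F\|_2\ll\|\M_HF\|_2$.
\end{proposition}

\begin{proof}
Let $\beta_1<\dots<\beta_m$ be the arguments in $(0,\pi)$ of the points of $\Omega$, and let $\beta_0:=0$. The linear form $\ell_i(a,b):=b\cos\beta_i-a\sin\beta_i$ is positive at $n\in\Omega$ exactly when $\arg n>\beta_i$. Put $H:=\sum_{i=0}^{m-1}c_i\max(\ell_i,0)$, with each $c_i>0$ large in terms of the earlier ones. Then $0<H(n)<H(n')$ for $n,n'\in\Omega$ with $\arg n<\arg n'$.

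Suppose $N^{-2/3}\leq|x|\leq N^{-1/2}$ and $|\arg x|\leq\pi/4$. The points of $\Omega$ with $n\cdot x>0$ are those with $\arg n<\beta^*:=\arg x+\pi/2$, so they form a sublevel set of $H$. Taking imaginary parts,
\[ \M_HF(x)\geq\sum_{n\in\Omega,\ n\cdot x>0}\frac{\sin(2\pi n\cdot x)}{|n|}.\]
We compare this sum with the integral over the sector $|y|\leq N$, $0<\arg y<\beta^*$. The function $\sin(2\pi y\cdot x)/|y|$ is $O(\min(1,1/|y|))$ and has gradient $O(|x|/|y|)$. The unit squares inside the sector thus give an error $O(N|x|)$, and those meeting its boundary give $O(\log(N))$. Both errors are $O(1/|x|)$. In polar coordinates, with the angle measured from the edge $y\cdot x=0$, the integral is
\[ \int_0^{\beta^*}\frac{1-\cos(2\pi N|x|\sin\beta)}{2\pi|x|\sin\beta}\,d\beta\geq\frac1{2\pi|x|}\int_0^{1/\sqrt2}\frac{1-\cos(2\pi N|x|u)}{u}\,du\gg\frac{\log(N)}{|x|}.\]
Squaring and integrating over these $x$ gives $\|\M_HF\|_2^2\gg\log^3(N)$, while $\|F\|_2^2\ll\log(N)$.
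\end{proof}

We now come to the tree. Fix $k\geq2$, and let $\mathcal T_k$ be the set of the $2^k-1$ words of length less than $k$ in the letters $\pm1$, including the empty word. For a word $s$ we write $s^j:=(s_1,\dots,s_{j-1})$. Given vectors $v_I\in\Z^2$ for $I\in\mathcal T_k$, the \emph{block} of a word $I$ of length $j-1$ is
\[ B_I:=\Big\{v_I+\sum_{i=1}^{j-1}m_iv_{I^i}:\ m_i\in\Z,\ |m_i|\leq2^{k+1}\Big\}.\]
We call the family $(v_I)$ \emph{independent} if $\sum_{j=1}^km_jv_{s^j}\neq0$ for every $s\in\{\pm1\}^k$ and every nonzero $m\in\Z^k$ with $\max_j|m_j|\leq2^{k+1}$. An \emph{ordering} is a bijection $\sigma:\mathcal T_k\to\{1,\dots,2^k-1\}$. The following is the form of the rearrangement theorem that we need.

\begin{proposition}\label{tree}
There is an ordering $\sigma$ with the following property. For any independent family $(v_I)$ and any $0<\epsilon\leq1/2$, there are trigonometric polynomials $u_I$ on $\T^2$, with spectra in the blocks $B_I$, such that $|\sum_Iu_I|\leq1$ everywhere and
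\[ \max_{\ell\geq0}\Big|\sum_{\sigma(I)\leq\ell}u_I(x)\Big|\geq\frac{\epsilon k}{16}\]
outside a set of measure $O(k\epsilon^2+1/k)$. The implied constant is absolute.
\end{proposition}

\begin{proof}
Define trigonometric polynomials in $\theta=(\theta_1,\dots,\theta_k)\in\T^k$ by
\[ \Phi_0:=0,\qquad c_j:=\epsilon(1-|\Phi_{j-1}|^2),\qquad\Phi_j:=\Phi_{j-1}+c_je(\theta_j).\]
Since $r+(1-r^2)/2\leq1$, induction gives $|\Phi_j|\leq1$ and $0\leq c_j\leq\epsilon$. The function $c_j$ depends only on $\theta_1,\dots,\theta_{j-1}$, and both $c_j$ and $\Phi_j$ have degree at most $2^j$ in each variable. The increments $c_je(\theta_j)$ are orthogonal, so $\int|\Phi_j|^2\leq k\epsilon^2$.

Let $w_1$ be the Fej\'er mean of degree $2^k$ of the indicator function of $[-1/4,1/4]\subset\T$, and let $w_{-1}:=1-w_1$. Both take values in $[0,1]$, and
\begin{equation}\label{fejer}
\int_\T w_1(y)\cos(2\pi y)\,dy=\frac{2^k}{(2^k+1)\pi}\geq\frac14,\qquad\int_\T w_1w_{-1}\ll2^{-k/2}.
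\end{equation}
For the second estimate, note that $w_1w_{-1}\leq|w_1-\mathbf 1_{[-1/4,1/4]}|$, and apply Parseval's identity to this difference, whose $n$th coefficient is $O(\min(2^{-k},1/|n|))$.

For a word $I=(s_1,\dots,s_{j-1})$ with $j\leq k+1$, put $W_I(x):=\prod_{i<j}w_{s_i}(v_{I^i}\cdot x)$. For $j\leq k$ put
\[ u_I(x):=W_I(x)\,c_j(v_{I^1}\cdot x,\dots,v_{I^{j-1}}\cdot x)\,e(v_I\cdot x).\]
By the degree bounds, the spectrum of $u_I$ lies in $B_I$. The weight $W_I$ of a word in $\mathcal T_k$ is the sum of the weights of its two one-letter extensions, so the weights of the words of any given length sum to $1$. For $s\in\{\pm1\}^k$, let $\theta(x,s)\in\T^k$ have coordinates $\theta_j=v_{s^j}\cdot x$. Then
\[ \sum_{I\in\mathcal T_k}u_I(x)=\sum_{s\in\{\pm1\}^k}W_s(x)\Phi_k(\theta(x,s)),\]
which has absolute value at most $1$.

The numbers $t(s_1,\dots,s_m):=\sum_{i\leq m}s_i2^{-i}$ are distinct for distinct words. We let $\sigma$ list $\mathcal T_k$ in increasing order of $t$. For $s\in\{\pm1\}^k$, the sum $U_s:=\sum_{t(I)<t(s)}u_I$ is one of the partial sums in the statement, and it contains $u_{s^j}$ exactly when $s_j=1$. The other words of length $j-1$ contribute at most $\epsilon(1-W_{s^j})$ in absolute value, and replacing the factor $W_{s^j}$ in $u_{s^j}$ by $1$ costs at most the same amount. Write $\theta=\theta(x,s)$. We have $1-W_{s^j}\leq\sum_{i=1}^kw_{-s_i}(\theta_i)$ and $c_j\cos(2\pi\theta_j)\geq\epsilon\cos(2\pi\theta_j)-\epsilon|\Phi_{j-1}|^2$. Hence
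\begin{equation}\label{YZ}
\operatorname{Re}U_s(x)\geq\epsilon(Y-Z),
\end{equation}
where
\[ Y:=\sum_{j:\,s_j=1}\cos(2\pi\theta_j),\qquad Z:=\sum_{j=1}^k|\Phi_{j-1}(\theta)|^2+2k\sum_{j=1}^kw_{-s_j}(\theta_j)\geq0.\]

Now choose $(x,s)\in\T^2\times\{\pm1\}^k$ at random with density $W_s(x)$. Then $x$ is uniformly distributed. For fixed $s$, each of $W_sY$, $W_sY^2$ and $W_sZ$ is a trigonometric polynomial in $\theta$ of degree at most $2^{k+1}$ in each variable. Since the family is independent, its integral over $x\in\T^2$ equals its constant term, which is its integral over $\theta\in\T^k$. We may therefore compute $\E Y$, $\E Y^2$ and $\E Z$ as if the pairs $(\theta_j,s_j)$ were independent with density $w_{s_j}(\theta_j)$. In that model $\theta$ is uniform on $\T^k$, and (\ref{fejer}) gives
\[ \E Y\geq k/4,\qquad\operatorname{Var}Y\leq k,\qquad\E Z\ll k^2\epsilon^2+k^22^{-k/2}.\]
By the inequalities of Chebyshev and Markov, $Y\geq k/8$ and $Z\leq k/16$ except with probability $O(k\epsilon^2+1/k)$. The claim follows from (\ref{YZ}).
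\end{proof}

The main point is that $h$ produces every ordering of the blocks.

\begin{proposition}\label{pattern}
For every ordering $\sigma$ of $\mathcal T_k$ there is an independent family $(v_I)$ such that, for all $I$ and all $(a,b)\in B_I$,
\[ |h(a,b)-\sigma(I)|<\frac14\qquad\text{and}\qquad0<a\leq2^{Ck^2},\]
where $C$ is an absolute constant.
\end{proposition}

\begin{proof}
Let $Q:=200\cdot8^k$ and $\eta:=2^{-k}/50$. For $I$ of length $j-1$ we set
\[ v_I:=2\sigma(I)\,(Q^{2j},Q^j).\]
Consider a sum $\sum_{i<j}m_iv_{I^i}$ with $|m_i|\leq2^{k+1}$. The absolute value of either of its coordinates, divided by the corresponding coordinate of $v_I$, is at most
\[ 2^{k+1}\cdot2^k\sum_{i<j}Q^{i-j}\leq\frac{4^{k+1}}Q=\eta.\]
In a nontrivial combination along a branch, the last nonzero term therefore cannot be cancelled. This proves independence.

It also shows that any $(a,b)\in B_I$ has $a=2\sigma(I)Q^{2j}(1+\alpha)$ and $b=2\sigma(I)Q^j(1+\beta)$ with $|\alpha|,|\beta|\leq\eta$. This gives the bounds on $a$, and
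\[ h(a,b)=\frac{b^2}{\sqrt{a^2+b^2}+a}=\sigma(I)\cdot\frac{(1+\beta)^2}{1+\alpha}\cdot\frac2{1+\sqrt{1+b^2/a^2}}.\]
The middle factor is within $4\eta$ of $1$. Since $b/a\leq2/Q$, the last factor lies in $[1-\eta,1]$. Thus $|h(a,b)-\sigma(I)|\leq6\eta\,2^k<1/4$.
\end{proof}

\begin{corollary}\label{planar}
For $k\geq2$ and $0<\epsilon\leq1/2$ there is a trigonometric polynomial $F$ on $\T^2$ with $|F|\leq1$ such that $\M_hF\geq\epsilon k/16$ outside a set of measure $O(k\epsilon^2+1/k)$. Its frequencies $(a,b)$ satisfy $0<a\leq2^{Ck^2}$ and $0<h(a,b)<2^k$. In particular, the choice $\epsilon=k^{-2/3}$ gives polynomials $F_k$, $k\geq3$, with $|F_k|\leq1$ and $\M_hF_k\to\infty$ in measure.
\end{corollary}

\begin{proof}
Apply Proposition \ref{pattern} to the ordering of Proposition \ref{tree}, and let $F:=\sum_Iu_I$. The terms of $F$ with $h(n)\leq\ell+1/2$ add up to $\sum_{\sigma(I)\leq\ell}u_I$.
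\end{proof}

\section{Proof of Theorem \ref{coneThm}}

Let $F$ be as in Corollary \ref{planar}, let $A:=\lceil2^{Ck^2}\rceil$, and put
\[ f(x):=e(Ax_d)F(x_1-x_d,x_2).\]
The frequencies of $f$ have the form $(a,b,0,\dots,0,A-a)$ with $a\leq A$. By (\ref{restrict}) and (\ref{hdef}),
\[ \sup_{R\leq A+2^k}|S_R^Df(x)|=\M_hF(x_1-x_d,x_2).\]
Taking $F=F_k$ and applying Proposition \ref{baire}, we obtain the first assertion.

Given a large $N$, we take the largest $k$ with $A+2^k\leq N$, so that $k\gg(\log(N))^{1/2}$. We choose $\epsilon=ck^{-1/2}$, with $c>0$ an absolute constant so small that the exceptional set has measure at most $1/2$ for large $k$. Since $\|f\|_2\leq1$, we conclude that $\Delta_D(N)\gg k^{1/2}\gg(\log(N))^{1/4}$. \qed

\section{Proof of Theorem \ref{smoothThm}}\label{sec:smooth}

We call a seminorm on $\R^d$ \emph{flat} if it is smooth away from the origin and is a constant multiple of $|\xi_d|$ on a cone about the $\xi_d$ axis. The gauge of $K$ will be an infinite sum of flat seminorms. Each term will impose an ordering on a finite set where the earlier terms are constant.

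We use the following regularization (cf. \cite{Sc}). Let $J$ be a random $d\times d$ matrix whose density is smooth, depends only on the Hilbert-Schmidt norm, and is supported near $0$. For a seminorm $q$, put
\[ \widetilde q(\xi):=\E\,q(\xi+J\xi)=|\xi|^{-d}\int q(z)\Psi\Big(\frac{z-\xi}{|\xi|}\Big)dz,\]
where $\Psi$ is the (smooth, radial) density of a column of $J$. The first expression shows that $\widetilde q$ is a seminorm, and the second that it is smooth away from the origin. As the support shrinks, $\widetilde q\to q$ uniformly on bounded sets. If $q$ is linear on $\xi+|\xi|\operatorname{supp}\Psi$, then $\widetilde q(\xi)=q(\xi)$. If $q$ is a multiple of the Euclidean norm there, then $\widetilde q(\xi)$ is $q(\xi)$ times a positive constant depending only on $\Psi$.

Fix a small $\delta>0$. For $j\geq0$, we regularize $\max(|\xi_d|,(1-\delta2^{-j})|\xi|)$ with sufficiently small support to obtain a flat norm $r_j$. It is a positive multiple of $|\xi|$ outside a cone about the $\xi_d$ axis, and the aperture of this cone tends to $0$ as $j\to\infty$. We may also assume $|r_0-1|\leq2\delta$ on the unit sphere.

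Let $\Omega\subset\Z^2$ be finite, and let $H$ be a sublinear function which is positive on $\Omega$. For an integer $A\geq1$ and $n=(a,b)$, write $n_A:=(a,b,0,\dots,0,A)$. We say that $q$ \emph{realizes} $(\Omega,H)$ at height $A$ if $q(n_A)<q(n'_A)$ whenever $n,n'\in\Omega$ and $H(n)<H(n')$. We claim that some flat seminorm does so, whatever the value of $A$.

To see this, choose for each $m\in\Omega$ a linear form $\ell_m\leq H$ with $\ell_m(m)=H(m)$. After multiplying $H$ by a small constant, we have $|\ell_m(n)|\leq1$ for all $m,n\in\Omega$. Take $0<c<\min_\Omega H$, so that $c<1$, and let
\begin{equation}\label{poly}
q(\xi):=\max\Big(|\xi_d|,\ \max_{m\in\Omega}\big|\ell_m(\xi_1,\xi_2)+(1-c/A)\xi_d\big|\Big).
\end{equation}
Near the $\xi_d$ axis, $q=|\xi_d|$. For $n\in\Omega$ the numbers $\ell_m(n)+A-c$ are at least $-A$, and the largest is $H(n)+A-c>A$. Thus $q(n_A)=H(n)+A-c$. A sufficiently fine regularization preserves the finitely many strict inequalities, which proves the claim.

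Set $p_0:=r_0$, and suppose that a flat norm $p_{j-1}$ has been defined. Choose an integer $C_j$ so that $p_{j-1}$ and $r_j$ are multiples of $|\xi_d|$ where $|\xi_d|\geq C_j|(\xi_1,\dots,\xi_{d-1})|$. We select a polynomial $G_j$ with spectrum $\Omega_j$, a sublinear function $H_j$, and an integer $N_j\geq\max_{\Omega_j}|n|$ as follows. For odd $j$, we take $G_j:=F_{j+2}$ from Corollary \ref{planar} and $H_j:=h$. For even $j$, we take the polynomial and the function of Proposition \ref{sector}, with a large $N=N_j\geq\max(C_j,j)$. Let $q_j$ be a flat seminorm realizing $(\Omega_j,H_j)$ at height $A_j:=C_jN_j$, and put
\[ p_j:=p_{j-1}+\epsilon_j(q_j+r_j).\]
Both $p_{j-1}$ and $r_j$ are constant on the points $n_{A_j}$, $n\in\Omega_j$. So $p_j$ realizes $(\Omega_j,H_j)$ at height $A_j$ for any $\epsilon_j>0$. We take $\epsilon_j$ so small that the new term has $C^j$ norm at most $\delta2^{-j}$ on the unit sphere, and changes each strict inequality from an earlier stage by less than $2^{-j}$ times its original margin.

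The limit $p_\infty$ of the $p_j$ is a norm, smooth away from the origin and within $3\delta$ of $1$ on the unit sphere. It realizes every $(\Omega_j,H_j)$ at height $A_j$. Let $K$ be its unit ball. Near any $\xi$ off the axis, $p_\infty$ is the sum of a convex function and a positive multiple of $|\xi|$. Its Hessian is thus positive definite on every hyperplane through the origin not containing $\xi$. Hence $\partial K$ has positive curvature away from its two points on the axis.

Let $f_j(x):=e(A_jx_d)G_j(x_1,x_2)$. Every sublevel set of $H_j$ in $\Omega_j$ is a sublevel set of $n\mapsto p_\infty(n_{A_j})$, so (\ref{restrict}) gives
\[ \sup_R|S_R^Kf_j(x)|\geq\M_{H_j}G_j(x_1,x_2).\]
The odd $j$ and Proposition \ref{baire} yield the divergent series. For even $j$ we have $A_j\leq N_j^2$, so the spectrum of $f_j$ lies in $4N_j^2K$. Proposition \ref{sector} then gives $\Delta_K(4N_j^2)\gg\log(N_j)$. \qed

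\section{Proof of Theorem \ref{groupThm}}\label{sec:group}

We first find the function $h$ inside the gauge $p$ on $\mathfrak g$. Let $\xi_0$ be a vertex of $P$ orthogonal to a root $\alpha$, and let $Y_0:=\alpha/|\alpha|$. The function $r\mapsto p(\xi_0+rY_0)$ is convex and piecewise linear. It is even, because the reflection in $\alpha$ preserves $P$ and fixes $\xi_0$. It therefore equals $1+\kappa|r|$ for small $r$, with $\kappa\geq0$. As a vertex is not the midpoint of a segment in $P$, we have $\kappa>0$.

The root $\alpha$ determines a subalgebra of $\mathfrak g$ isomorphic to $\mathfrak{su}(2)$, with an orthonormal basis $Y_0,Y_1,Y_2$ in which $Y_1,Y_2$ are orthogonal to $\mathfrak t$. The corresponding subgroup fixes $\xi_0$, since $\langle\alpha,\xi_0\rangle=0$, and it acts on the subalgebra by all rotations. For $c$ near $1$ and small $(a,b)$ we thus have
\[ p(c\xi_0+aY_1+bY_2)=p\big(c\xi_0+\sqrt{a^2+b^2}\,Y_0\big)=c+\kappa\sqrt{a^2+b^2}.\]
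Take $c=1-\kappa a$. The vectors $\xi_1:=Y_1-\kappa\xi_0$ and $\xi_2:=Y_2$ are linearly independent, and for small $(a,b)$,
\begin{equation}\label{section}
p(\xi_0+a\xi_1+b\xi_2)=1+\kappa h(a,b).
\end{equation}

Let $\Lambda>1$ and $0<\delta<1$. By Corollary \ref{planar} there is a polynomial $F$, with spectrum $\Omega$, such that $|F|\leq1$ and the open set $\{\M_hF>\Lambda\}$ has measure greater than $1-\delta$. After multiplying $\xi_1$, $\xi_2$ and $\kappa$ by the same small positive number, (\ref{section}) holds on all of $\Omega$. Choose positive numbers $\tau_1,\dots,\tau_m\notin h(\Omega)$ so that every nonzero partial sum in the definition of $\M_hF$ is one of
\[ F^{(\ell)}(x):=\sum_{h(n)\leq\tau_\ell}\widehat F(n)e(n\cdot x),\]
and put $r_\ell:=1+\kappa\tau_\ell$.

For $n=(a,b)\in\Omega$ and $g$ near the identity, let $\phi_n(g):=\langle\xi_0+a\xi_1+b\xi_2,\log g\rangle$. At the identity, $p(\nabla\phi_n)=1+\kappa h(n)$. So there is an open neighborhood $V$ of the identity, on which $\log$ is a chart, with the following property for all $n$ and $\ell$: throughout $V$ we have $p(\nabla\phi_n)<r_\ell$ if $h(n)<\tau_\ell$, and $p(\nabla\phi_n)>r_\ell$ if $h(n)>\tau_\ell$.

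Cover $G$ by finitely many translates $g_\nu V$, and choose disjoint compact sets $\Gamma_\nu\subset g_\nu V$ of total measure greater than $1-\delta$. Take smooth functions $0\leq\psi_\nu\leq1$, with disjoint supports contained in the sets $g_\nu V$, such that $\psi_\nu=1$ on $\Gamma_\nu$. On $g_\nu V$ we write $X_\nu(g):=\log(g_\nu^{-1}g)$ and $y_\nu:=(\langle\xi_1,X_\nu\rangle,\langle\xi_2,X_\nu\rangle)$. Define
\[ f_t(g):=\sum_\nu\psi_\nu(g)\sum_{n\in\Omega}\widehat F(n)e(t\phi_n(g_\nu^{-1}g))=\sum_\nu\psi_\nu(g)\,e(t\langle\xi_0,X_\nu(g)\rangle)\,F(ty_\nu(g)).\]
This function is smooth and $|f_t|\leq1$. Since $\nabla$ commutes with left translations, Proposition \ref{local} applies to each of the finitely many terms of the double sum. It shows that $S^P_{tr_\ell}f_t$ differs by $o(1)$ in $L^2(G)$ from the last expression with $F$ replaced by $F^{(\ell)}$. As the supports are disjoint, we obtain
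\begin{equation}\label{transfer}
\Big\|\max_{\ell\leq m}|S^P_{tr_\ell}f_t|-\sum_\nu\psi_\nu\,\M_hF(ty_\nu)\Big\|_{L^2(G)}\to0\qquad(t\to\infty).
\end{equation}

Haar measure is absolutely continuous in the chart $X_\nu$, and $\xi_1,\xi_2$ are linearly independent. By the Riemann-Lebesgue lemma, $\int_{\Gamma_\nu}e(t\,n\cdot y_\nu(g))\,dg\to0$ for each nonzero $n\in\Z^2$. The image of Haar measure on $\Gamma_\nu$ under $ty_\nu$ therefore converges weakly to $|\Gamma_\nu|$ times Lebesgue measure on $\T^2$. For large $t$, it follows that the sum over $\nu$ in (\ref{transfer}) exceeds $\Lambda$ on a set of measure greater than $(1-\delta)^2$. Hence $\sup_R|S_R^Pf_t|>\Lambda-1$ outside a set of measure at most $3\delta$, once $t$ is large enough. Since $\Lambda$ and $\delta$ were arbitrary, the theorem follows from Proposition \ref{baire}. \qed

\section{Remarks}\label{sec:remarks}

\begin{itemize}
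\item Our results do not decide the case of the Euclidean ball, or of any convex body in the plane. Theorem \ref{smoothThm} does show that a proof for the ball in dimension $d\geq3$ must use more than smoothness and strict convexity. We also do not know the true order of $\Delta_D(N)$ between $(\log(N))^{1/4}$ and $\log(N)$.

\item Let $G$ be nonabelian of rank at least two. The boundary of any invariant polytope $P$ contains a point $\xi$ orthogonal to a root. For $\eta>0$, the convex hull of $P$ and the Weyl orbit of $(1+\eta)\xi$ has a vertex in that orbit. So the polytopes covered by Theorem \ref{groupThm} are dense. We have no result when no vertex is orthogonal to a root, which is always the case on $SU(2)$.

\item The constant in Fefferman's theorem for polytopes in $\R^3$ can grow at least like the logarithm of the number of facets. Indeed, apply (\ref{poly}) with $A=1$ to the example of Proposition \ref{sector}, and include $|\xi_1|/N$ and $|\xi_2|/N$ in the maximum. This leaves the values at the points $n_A$ unchanged. The unit ball is then a polytope with $O(N^2)$ facets whose maximal operator has norm $\gg\log(N)$.

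\item For double Walsh series the approach of \cite{LL} applies to the disc itself, with no need for blocks. Let $\varphi:\Z_2^s\to\Z$ be injective, and expand it as $\varphi(u)=c_0+\sum_{\gamma\neq0}c_\gamma[\gamma\cdot u]$, where $[\gamma\cdot u]\in\{0,1\}$. Each set $2^r(\Z+\sqrt2\,\Z)$ is dense. So we may choose integer pairs $(a_\gamma,b_\gamma)$ in turn, each divisible by a power of two exceeding the absolute values of all earlier entries, with $\sum_\gamma|a_\gamma+\sqrt2\,b_\gamma-c_\gamma|<1/4$. Put $m(u):=\sum_\gamma(a_\gamma[\gamma\cdot u]+\max(-a_\gamma,0))$, and define $n(u)$ in the same way from the $b_\gamma$. Let $A$ and $B$ be multiples of a high power of two, with $A\to\infty$ and $B/A\to\sqrt2$. No carries occur, so $u\mapsto(A+m(u),B+n(u))$ is affine for digitwise addition. Also
\[ (A+m(u))^2+(B+n(u))^2=A^2+B^2+2A\big(m(u)+\sqrt2\,n(u)+o(1)\big),\]
so these frequencies eventually enter the disc in the order given by $\varphi$. Circular Walsh-Paley sums therefore contain every finite rearrangement of the Walsh system. Some rearranged Walsh series with square-summable coefficients diverges almost everywhere \cite{KS}, so their maximal operator is not of weak type $(2,2)$. By Stein's maximal principle \cite{St}, there is an $f\in L^2([0,1]^2)$ whose circular Walsh-Paley sums diverge almost everywhere. For divergence of multiple Walsh series in $L^p$ with $p<2$, see Harris \cite{Ha}.
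\end{itemize}

\end{document}
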